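# On Negatively Curved Sectors in Three-Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no sector of a complete, simply connected surface with Gauss curvature $K\le -1$ has a $C^2$ isometric immersion in $\mathbb R^3$. In particular, Efimov's theorem on the Lobachevsky half-plane holds for variable curvature, with no lower bound on $K$ and no condition on its derivatives. The proof works in a frame that rotates with the Gauss map, and it includes a short proof of a quantitative form of Efimov's concavity lemma.

## 1 Introduction

Hilbert [6] showed that the hyperbolic plane has no isometric immersion in $\mathbb R^3$, and Efimov strengthened this theorem in two directions. He replaced the condition $K=-1$ by $K\le-1$ [1, 7]. Later, for $K=-1$, he replaced the plane by a half-plane [2]; the $C^2$ case is due to Vorob'eva [12]. Many smaller unbounded domains can be immersed, including horodiscs, strips of constant width, and wide classes of domains of variable curvature [9, 10].

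The two extensions have quite different proofs. The half-plane theorem rests on the net of asymptotic curves, and for variable curvature such arguments require bounds on the derivatives of $K$; see the survey [9] and the recent estimates in [11]. The theorem for $K\le-1$ rests on the convexity of the Gauss image. Gálvez, Martínez and Teruel [3] and Mendonça [8] extended it to surfaces with *compact* boundary, which they showed to have finite area. That conclusion fails for noncompact boundary, as the horodisc shows. To our knowledge it has remained open whether a half-plane with $K\le-1$ can be immersed.

In this paper we show that it cannot. Our main result, Theorem 7, says that even a sector of arbitrarily small angle admits no immersion. Roughly speaking, far from the boundary the Gauss map must run along thin strips around great circles. If such a strip bends by an amount $w$, then a portion of it with area $a$ on the surface can be crossed by a path of length
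$$L\le C\big(1+\sqrt{a/w}\big).$$
On the other hand, a path of length $L$ across a sector cuts off area at most $L$. Summing these two inequalities over the strips shows that a smaller sector has finite area, which is absurd.

Section 2.1 states the properties of the strips that we need, and Sections 2.2–2.4 derive the theorem from them. The properties are proved in Section 3, using a lemma from the appendix. Several ingredients have classical origins. Lemma 8 is a quantitative form of Efimov's main lemma [1, 7], and its vector fields take the place of his chains of asymptotic arcs. The sweeping argument in Lemma 9 is modeled on the way that lemma is used in [7], and on the Hartogs continuity principle. Identity (4) is a relative of the integral formula used by Heinz [5].

### 1.1 Background: Support Functions in a Rotating Frame

Let $M$ be a smooth, complete, simply connected surface with $K\le-1$. A *sector* is a region between two distinct geodesic rays from a point $o$. Throughout, we suppose that $f:S\to\mathbb R^3$ is a $C^2$ isometric immersion of an open sector, whose angle we may take to be less than $\pi$.

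The Gauss equation holds at this regularity [4], so the Gauss map $\nu$ is a $C^1$ local diffeomorphism that does not decrease area. A *lift* of a subset of the sphere is a continuous right inverse of $\nu$ on it. Two lifts of a connected set that agree at one point agree everywhere. A lift of a compact set extends to a neighborhood, and a lift with values in a compact set has bounded derivative.

A *flat chart* assigns to $y\in\mathbb R^2$ the direction of $e_0+y_1e_1+y_2e_2$, where $(e_0,e_1,e_2)$ is orthonormal. On a lift, put $H=\langle f,e_0+y_1e_1+y_2e_2\rangle$. Then $\nabla H=(\langle f,e_1\rangle,\langle f,e_2\rangle)$, so $H$ is $C^2$, and
$$\det D^2H=\frac1{K(1+|y|^2)^2}\in[-1,0),\qquad |df|\le\sqrt{1+|y|^2}\;|d\nabla H|.\tag{1}$$

We also need coordinates that wind around a great circle. Given an orthonormal basis $(e_1,e_2,N)$, which we call an *axis*, let $e_r=\cos\theta\,e_1+\sin\theta\,e_2$ and $e_\theta=de_r/d\theta$. Let $S_N$ be the set of pairs $(x,\theta)\in S\times\mathbb R$ such that $\nu(x)$ is a positive multiple of $e_r(\theta)+tN$ for some $t$. It carries the metric pulled back from $S$, and $\Phi=(\theta,t):S_N\to\mathbb R^2$ is a local diffeomorphism. We speak of lifts under $\Phi$ as well. The lines $\theta=\text{const}$ are *meridians*. The other great circles are the graphs of the *sinusoids* $A\cos\theta+A'\sin\theta$.

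Put $h=\langle f,e_r+tN\rangle$, $z=\langle f,N\rangle$ and $\sigma=\langle df,e_\theta\rangle$. Then $z=h_t$ and
$$f=(h-tz)e_r+h_\theta e_\theta+zN,\quad df=\sigma e_\theta+(N-te_r)\,dz,\quad \sigma=dh_\theta+(h-tz)\,d\theta.\tag{2}$$
Since $K<0$, the form $dz\wedge\sigma$ is a positive multiple of $d\theta\wedge dt$. The area element of the surface is $\sqrt{1+t^2}\,dz\wedge\sigma$, and it is at most $d\theta\wedge dt$. The word "area" always refers to the surface, while $|U|$ denotes Lebesgue measure in a coordinate plane.

### 1.2 Depth, Boxes, and Enlargements

The *depth* of a subset of $S$ or $S_N$ is its distance in $M$ from $\partial S$.

A *gauge* consists of a sinusoid $s$ and a number $b>0$. It defines a coordinate $u=(t-s(\theta))/b$ and *boxes* $Q_\Lambda=\{|\theta|\le\Lambda,\ |u|\le\Lambda\}$. The *enlargement* $Z^\Lambda$ of a set $Z\subset S_N$ consists of the endpoints of paths of length at most $\Lambda$ that start in $Z$ and are mapped by $\Phi$ into $Q_\Lambda$.

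Unless stated otherwise we use the standard gauge $s=0$, $b=1$. For other gauges, constants may depend on upper bounds for $|s|$ and $b$, but not on a lower bound for $b$.

## 2 Derivation of the Area Bound

### 2.1 Conditions on Deep Strips

If $\nu$ could fold a strip over itself, or leave a slit in it, we could not integrate by parts there. The following proposition excludes this behavior at large depth.

**Proposition 1.** *For every $\Lambda$ there are $\Lambda'$ and $D$ with the following property. In any gauge, let $Z\subset S_N$ be path-connected, with $\Phi(Z)\subset Q_\Lambda$ and depth at least $D$.*

1. *$\Phi$ is injective on $Z$.*
2. *Any two points of $Z$ with $|\theta-\theta_0|\le\frac1{30}$ are joined by a path in $Z^{\Lambda'}$ on which $|\theta-\theta_0|\le\frac1{15}$. We call it a narrow path.*
3. *If $Z$ contains lifts of two graphs over $-1\le\theta\le11$, then over $0\le\theta\le10$ these extend to a lift, with values in $Z^{\Lambda'}$, of the region between the graphs.*

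We also need graphs to which part 3 can be applied.

**Definition 2.** A point $y\in S_N$ is *$\eta$-adapted* if it has depth at least $1/\eta$, lies over $Q_{1/\eta}$, and $|t|\le\eta$ on $y^{1/\eta}$. A *ring* at $y$ is a lift of a graph $t=s(\theta)+2b$ over $[-1,11]$, where $s$ is a sinusoid, $b\ne0$, and $|t(y)-s(\theta(y))|\le|b|$.

**Theorem 3.**

1. *For every $\eta>0$ and every sufficiently deep $x\in S$, there is an axis for which $(x,0)$ is an $\eta$-adapted point of $S_N$.*
2. *For every $\Lambda$ and $\eta\le1/\Lambda$ there is $\eta'>0$ with the following property. If $Z$ is path-connected, lies over $Q_\Lambda$, has depth at least $1/\eta'$, and contains an $\eta'$-adapted point, then all points of $Z$ are $\eta$-adapted.*
3. *There are $\eta_0$ and $\Lambda_0$ such that every $\eta_0$-adapted point $y$ with $-1\le\theta(y)\le11$ has a ring contained in $y^{\Lambda_0}$.*

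Both results are proved in Section 3. In the present section we fix one such ring at each point covered by part 3.

To measure the bending of a strip, let
$$\chi_0=1-\cos\tfrac{2\theta}3,\qquad \psi=\chi_0+\chi_0''\in[\tfrac49,\tfrac{14}9].$$
The *bending* of an arc $\lambda$ that crosses the strip $0\le\theta\le3\pi$ from left to right is $\varphi(\lambda)=\int_\lambda\psi\,t\,d\theta$. It increases when the arc moves upward. Since $\chi_0$ and $\chi_0'$ vanish at $0$ and $3\pi$, sinusoids have bending zero, and the graph of $s+2b$ over $[0,3\pi]$ has bending $6\pi b$.

**A model example.** On the thin end of the pseudosphere, $t$ is comparable to $e^{-\ell}$, where $\ell$ is arclength along a profile curve. The region $w\le t\le t_1$, $0\le\theta\le3\pi$ has area $a\approx t_1$, and its lower side has bending comparable to $w$. The distance across it is about $\log(t_1/w)$, which is indeed $O(\sqrt{a/w})$. The difficulty in general is that $z$ may oscillate arbitrarily often across the strip.

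### 2.2 The Stokes Identities

A *leaf* is a component of a level set of $z$ in the region under consideration. Along a leaf, $\sigma$ has constant sign and $|\sigma|$ is arclength.

In this subsection we take $h$ to be smooth. For a constant $c$ and a function $\chi(\theta)$, put $h_c=h-ct$ and $\xi=\chi t\,d\theta-\chi'dt$. A direct calculation from (2) gives
$$\chi\sigma+(z-c)\xi=d(\chi h_\theta-\chi'h_c)+(\chi+\chi'')h_c\,d\theta.\tag{3}$$
Since $\partial_th_c=z-c$ and $d\xi=-(\chi+\chi'')\,d\theta\wedge dt$, differentiating (3) gives $d(\chi\sigma)=-dz\wedge\xi$. Hence
$$d\big((z-c)\chi\sigma+\tfrac12(z-c)^2\xi\big)=\chi\,dz\wedge\sigma-\tfrac12(\chi+\chi'')(z-c)^2\,d\theta\wedge dt.\tag{4}$$

**Lemma 4.** *Let $U$ be a region of area $a(U)$, bounded by an arc $\lambda\subset\{z=c\}$ and a segment of the meridian $\theta=\theta_0$. Put $m(U)=\iint_U|z-c|\,d\theta\,dt$. Then*
$$\int_\lambda\big(1-\cos(\theta-\theta_0)\big)|\sigma|\;\le\; m(U)\;\le\;2\sqrt{a(U)\,|U|}.$$

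*Proof.* Take $\chi=1-\cos(\theta-\theta_0)$. Then $\chi+\chi''=1$, and $\chi=\chi'=0$ on the meridian. The first inequality follows from (3) and Stokes' theorem. Integrating (4) gives $\iint_U(z-c)^2\le4a(U)$, and the second follows by Cauchy–Schwarz. ∎

### 2.3 Derivation of the Crossing Estimate

**Proposition 5.** *Let $g_0<g_1$ be analytic functions on $[0,3\pi]$ with $|g_i|\le\varepsilon\le1$ and $\varphi(g_0)\ge w>0$. Suppose that the region $\Omega$ between their graphs has a lift of area $a$ on which $|f-zN|+\varepsilon|z|\le B$. Then the distance $L$ between the graphs, measured in the lift, satisfies*
$$L\le C\big(B+\sqrt{a/w}\big)$$
*with an absolute constant $C$.*

*Proof.* We will use only (2) and $dz\wedge\sigma>0$. After a $C^2$-small perturbation we may therefore assume that $h$ is a polynomial, and that the restrictions of $z$ to the two vertical sides have nondegenerate critical points, all with distinct values.

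*Step 1: leaves are short.* As $z$ has no critical points, each leaf is a point or an arc with ends on $\partial\Omega$. By (3) with $\chi=1$, a leaf at level $c$ has length $\big|[h_\theta]+\int h_c\,d\theta\big|$. Here $|h_\theta|\le B$ and $|h_c|\le2B$. Replacing the leaf by a boundary arc with the same ends changes the integral by at most $\iint_\Omega|z-c|\le12\pi B$. Thus every leaf has length at most $CB$.

*Step 2: the tree of leaves.* The space of leaves is a finite tree, which we metrize by $|dz|$. The two graphs project to subtrees. If these meet, Step 1 finishes the proof. Otherwise parametrize the path between them by arclength $v\in(0,L_z)$. Except at finitely many vertices, the leaf $\lambda_v$ is an arc from the left side to the right side.

At a vertex, the leaf consists of two arcs $\alpha,\beta$ issuing from a point $P$ of tangency with a vertical side. By symmetry suppose that $P$ is on the left. There are two types.

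- **Type I.** The arc $\alpha$ ends on the right and $\beta$ ends on the left. The one-sided limits of $\lambda_v$ are $\alpha$ and $\alpha\cup\beta$.
- **Type II.** Both arcs end on the right. The one-sided limits are $\alpha$ and $\beta$.

In both cases the region $U$ between the two limits satisfies the hypothesis of Lemma 4, with $\theta_0=0$ in type I and $\theta_0=3\pi$ in type II. These regions have disjoint interiors.

Let $c$ be the value of $z$ on $\lambda_v$. For any smooth weight $k(\theta)$, Stokes' theorem gives
$$\frac{d}{dc}\int_{\lambda_v}k\,h_c\,d\theta=-\int_{\lambda_v}k\,t\,d\theta\tag{5}$$
between vertices. At a vertex, $\int_{\lambda_v}kh_c\,d\theta$ jumps by at most $m(U)\sup|k|$.

*Step 3: the length of the path in the tree.* By (3),
$$r(v):=\int_{\lambda_v}\chi_0|\sigma|=\Big|\int_{\lambda_v}\psi h_c\,d\theta\Big|.$$
Since $dz\wedge\sigma>0$, the sign of $\sigma$ along $\lambda_v$ is opposite to that of $dc/dv$. Hence (5) gives $r'(v)=\varphi(\lambda_v)$. This is an increasing function of $v$ and is at least $w$. The coarea formula gives $\int r\,dv\le2a$.

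Let $J$ be the interval on which $W\le\varphi(\lambda_v)<2W$, and let $v_0$ be its left end. The regions $U$ at the vertices inside $J$ have total measure at most $9W/4$. By Lemma 4 and Cauchy–Schwarz,
$$r(v)\ge W(v-v_0)-C\sqrt{aW}\qquad(v\in J).$$
Integrating over $J$ yields $|J|\le C\sqrt{a/W}$. Summing over $W=w,2w,4w,\dots$, we obtain
$$L_z\le C\sqrt{a/w}.\tag{6}$$

*Step 4: from the tree to the surface.* Let $\tau$ be the distance in the lift from the lower graph, and put
$$X=\langle f,e_2\rangle,\qquad I(v)=\tfrac12\int_{\lambda_v}h_c\,d\theta,\qquad G(v)=\min_{\lambda_v}\big(\tau+2|I(v)-X|\big).$$
Along leaves, $dX=\cos\theta\;\sigma$. If $x_-$ and $x_+$ are the left and right ends of $\lambda_v$, then (3) gives
$$2\big(I-X(x_\mp)\big)=\int_{\lambda_v}(1\pm\cos\theta)\,\sigma.\tag{7}$$
So at both ends $I-X$ is nonzero and has the sign of $\sigma$. Moving inward from either end, $|I-X|$ initially decreases at unit rate, while $\tau$ grows at most at unit rate. The minimum is therefore attained at an interior point.

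From that point follow the curve $\sigma=0$. By (2) and (5), $\tau$, $X$ and $I$ change at bounded rates with respect to $v$. Thus, between vertices, the continuous function $G$ has upper right derivative at most $C$.

At a vertex, write $m=m(U)$. The function $I$ jumps by at most $m/2$. Let $x$ be a minimizer on the incoming limit arc. If $x$ lies on the outgoing one, then $G$ increases by at most $m$. Otherwise let $\ell$ be the length of the leaf from $x$ to $P$. We claim that, with $I$ computed on $\alpha$,
$$|I-X(x)|\ge|I-X(P)|+\ell-2m.\tag{8}$$

In type I we have $x\in\beta$. If $e$ is the sign of $\sigma$, Lemma 4 gives $e(X(P)-X(x))\ge\ell-m$, and (7) gives $e(I-X(P))>0$. This proves (8). In type II we may assume $x\in\alpha$. Lemma 4 gives $\int_\alpha(1+\cos\theta)|\sigma|\le m$. Hence $|I-X(P)|\le m/2$ and $|X(x)-X(P)|\ge\ell-m$, and (8) follows again.

Since $P$ lies on both limit arcs and $\tau(P)\le\tau(x)+\ell$, inequality (8) shows that $G$ increases by at most $Cm$. By Lemma 4 these jumps sum to at most $C\sqrt a$.

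Finally, Step 1 and (7) give $G(0+)\le CB$ and $G(L_z-)\ge L-CB$. So $L\le C(B+L_z+\sqrt a)$. As $w\le C$, the result follows from (6). ∎

The rings allow us to remove the quantity $B$.

**Lemma 6.** *There are constants $\eta_1,\Lambda_1,C$ with the following property. Let $\mu$ be a lifted segment of the meridian $\theta=0$, with ends $y_0,y_1$. Suppose that all points of $\mu^{\Lambda_1}$ are $\eta_1$-adapted, and that the rings at $y_0$ and $y_1$ have bending at least $w>0$. Let $a$ be the area of $\mu^{\Lambda_1}$. Then $a\le C$, and $y_0$ is joined to $y_1$ in $\mu^{\Lambda_1}$ by a path of length at most $C(1+\sqrt{a/w})$.*

*Proof.* The bound on $a$ follows from injectivity. If the graphs of the rings $\Gamma_0,\Gamma_1$ at $y_0,y_1$ meet, then so do the rings, and a path of length $2\Lambda_0$ suffices. Otherwise Proposition 1 lifts the region $\Omega$ between them over $[0,3\pi]$ into $\mu^{\Lambda_1}$, for a suitable $\Lambda_1$.

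Let $\gamma$ be a shortest path across $\Omega$, let $L$ be its length, and translate so that $f(y_0)=0$. Applying Proposition 1 to $\Gamma_0\cup\gamma\cup\Gamma_1$ shows that $\Omega$ lies within bounded distance of this set. Hence $|z|\le L+C$ on $\Omega$ and on any fixed enlargement of it.

Let $y\in\Omega$ and $\theta\in\{0,\pi/2\}$. The meridian segment between $\Gamma_0$ and the ring at $y$ lifts into such an enlargement. Along it, $\langle f,e_r\rangle$ changes by $-\int t\,dz$. Integration by parts bounds this by $4\eta_1(L+C)$. Each ring lies within distance $\Lambda_0$ of its base point, so Proposition 5 applies with $\varepsilon=\eta_1$ and $B=C+7\eta_1L$. For small $\eta_1$ the last term is absorbed into the left side. ∎

By Proposition 1, we may take $\Lambda_1$ large enough for one more property. Whenever $y$ is $\eta_1$-adapted and $|\theta(y)|\le\frac1{30}$, a narrow path in $y^{\Lambda_1}$ joins $y$ to the point $\theta=0$ of its ring.

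### 2.4 Summation over the Sector

Choose closed sectors $V_0\subset V_1\subset V_2\subset\overline S$ with apex $o$, each lying strictly inside the next away from $o$. The two components of $\operatorname{int}V_2\setminus V_1$ are the *collars*. By comparison with the Euclidean plane, the distance from a point $x$ in one of these sectors to the complement of the next tends to infinity with $|ox|$.

A *cross-cut* is a simple arc in a collar that joins its two boundary rays. We have
$$\text{the area cut off by a cross-cut is at most its length.}\tag{9}$$
Indeed, in polar coordinates $dr^2+j^2d\omega^2$ about $o$, the function $j/\sinh r$ is nondecreasing in $r$. So $\int_0^Rj\,dr\le j(R,\omega)$, and the region cut off lies in the cone from $o$ over the arc.

**Theorem 7.** *Let $M$ be a smooth, complete, simply connected surface with $K\le-1$. No sector of $M$, and in particular no half-plane, has a $C^2$ isometric immersion in $\mathbb R^3$.*

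*Proof.* We choose a small $\eta$ and then large numbers $D$, $R'$ and $R$, in that order. Every subset of $S_N$ constructed below belongs to a path-connected set that lies over a fixed box, has depth at least $D/2$, and contains a base point $x\in V_0$ with $|ox|\ge R$. We take the axis supplied by Theorem 3(1) at $x$. By Theorem 3(2) and Proposition 1, all points of these sets are then $\eta$-adapted, and $\Phi$ is injective on them.

*Step 1: cells.* Cover the sphere by finitely many discs $\Delta_i$ of radius $\frac1{100}$, and let $\Delta_i'$ be the concentric open discs of radius $\frac1{10}$. A *cell* $Y$ of index $i$ is a component of $\nu^{-1}(\Delta_i')\cap\{\text{depth}>D\}$. Put
$$A_Y=\{x\in Y\cap V_0:\ \nu(x)\in\Delta_i,\ |ox|\ge R\}.$$
These sets cover all of $V_0$ except a compact part. Since $V_0$ has infinite area, it suffices to show that $\sum_Y\operatorname{area}(A_Y)<\infty$.

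*Step 2: area forces bending.* Fix a base point $x\in A_Y$ and regard $Y$ as a subset of $S_N$, with $\theta(x)=0$. Then $|\theta|\le\frac1{30}$ on $A_Y$. For $y\in A_Y$, the ring at $y$ lies over $V_1$ and has a graph $g_y=s_y+2b_y$. The definition of a ring gives
$$\operatorname{area}(A_Y)\le\sup_{y\in A_Y}\big(|b_y|+\|s_y-s_x\|_\infty\big).$$
Now $\varphi(g_y)=6\pi b_y$, and
$$\varphi(\max(g_x,g_y))-\varphi(\min(g_x,g_y))=\int_0^{3\pi}\psi\,|g_y-g_x|\,d\theta\ge C^{-1}\|s_y-s_x\|_\infty,$$
by equivalence of norms on the span of $1,\cos,\sin$. After replacing $N$ by $-N$ if necessary, we can therefore choose $y$ so that
$$w_Y:=\varphi(\max(g_x,g_y))>0,\qquad \operatorname{area}(A_Y)\le Cw_Y.\tag{10}$$
Call the rings at $x$ and $y$ the *base rings*.

*Step 3: going outward.* Start at the point $\theta=0$ of the higher base ring, and lift the meridian upward for as long as it stays over $V_2\cap\{|o\,\cdot|\ge R'\}$. It remains in $|t|\le\eta$. It lies in $Y$, because a narrow path joins its initial point to $x$ or $y$.

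Let $p$ be a point of this lift such that $p^{\Lambda_1}$ misses the base rings. By injectivity, the narrow path from $p$ to its ring stays above both base graphs, and so does that ring. Its bending is thus at least $w_Y$.

Lemma 6 now shows that the lift cannot leave every compact set, since any two sufficiently distant points on it would be within distance $C(1+w_Y^{-1/2})$ of each other. So the lift reaches either a boundary ray of $V_2$ or the arc $|o\,\cdot|=R'$.

The second case occurs for only finitely many cells. Indeed, the endpoint then lies in the compact part of that arc whose normals are within $\frac1{20}$ of the center of $\Delta_i$, and this set is covered by the disjoint open cells of index $i$. We discard these cells.

*Step 4: a short cross-cut.* Call a point $p$ of the lift *close* to a set if the projection of $p^{\Lambda_1}$ meets it. The initial point is close to $V_1$, and the final point is close to $M\setminus\operatorname{int}V_2$. For large $R'$ the collars are much wider than $\Lambda_1$ along the lift. So there is a subsegment $\mu$, no point of which is close to either set, whose ends are joined to the two sets by paths of length at most $\Lambda_1+1$ over $Q_{\Lambda_1}$.

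The set $\mu^{\Lambda_1}$ projects into a single collar, with bounded multiplicity. Let $a_Y$ be its area. Let $W_Y$ be its projection together with the two end paths, stopped at the boundary of the collar. By Lemma 6, the connected set $W_Y$ contains a cross-cut of length $\ell_Y\le C(1+\sqrt{a_Y/w_Y})$. Since $\ell_Y$ is large when $R'$ is large, (10) gives
$$\operatorname{area}(A_Y)\le C\,a_Y/\ell_Y^2.\tag{11}$$

*Step 5: each $W_Y$ meets boundedly many others.* Suppose that $W_{Y'}$ meets $W_Y$ at $p$. In the coordinates belonging to $Y'$, join $p$ to the segment $\mu'$ by a path in $W_{Y'}$. Mark boundedly many points on this path, with consecutive values of $\theta$ differing by at most $\frac1{30}$, and join them by narrow paths. Each narrow path has Gauss image of diameter less than $\frac15$.

Lift their concatenation from $p$ in the coordinates belonging to $Y$. By Theorem 3(2) it stays in $|t|\le\eta$, and each piece changes $\theta$ by less than $1$. So every such $Y'$ contributes a point of $\mu'$ to a single path-connected set over a fixed box.

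If two of these cells have the same index $i$, and their points have values of $\theta$ within $\frac1{30}$, then a narrow path joins those points over $\Delta_i'$ at depth greater than $D$. The two cells then coincide. This proves the claim.

*Step 6: summation.* Consider finitely many cells that have the same collar and satisfy $\ell_Y\le\ell$. Choose one, $Y_0$, whose cross-cut cuts off the most area. Any $W_Y$ disjoint from $W_{Y_0}$ lies in the region cut off, since otherwise its own cross-cut would cut off more. By (9), Step 5, and $a_Y\le C$,
$$\sum_{\ell_Y\le\ell}a_Y\le C\ell\qquad(\ell\ge1).$$
Together with (11), this gives
$$\sum_Y\operatorname{area}(A_Y)\le C\sum_{k\ge0}2^{-2k}2^{k}<\infty,$$
which is the required contradiction. ∎

## 3 Construction of Rings

It remains to prove Proposition 1 and Theorem 3. We first bound distances near a concave boundary arc in a flat chart. This lets us extend lifts at a bounded cost in depth. We then show that limits of enlargements are convex and have no extreme points, and we read off the rings from these limits.

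### 3.1 Distances near a Concave Arc

**Lemma 8.** *Let $\Omega\subset\{r\le|y|\le2\}$ be a closed Jordan domain, bounded by an arc of $|y|=r>0$ and a polygonal arc $Z$ that meets this circle only at its ends. Let $H$ be $C^2$ near $\Omega$, with $-1\le\det D^2H<0$. Then every point of $\Omega$ is joined to $Z$ by a path in $\Omega$ along which $\int|d\nabla H|\le C$, an absolute constant.*

*Proof.* By continuity it suffices to treat an interior point $x$. Put $\delta=|x|-r$. Let $\Omega'$ be the closure of the component of $\operatorname{int}\Omega\cap\{|y|<r+2\delta\}$ that contains $x$. It is a Jordan domain with $|\Omega'|\le C\delta$. The closure $T$ of $\partial\Omega'\setminus\{|y|=r\}$ is connected and lies in $Z\cup\{|y|=r+2\delta\}$.

Let $n_\pm$ be the unit vectors at angles $\pm\sqrt\delta/2$ from $x$. Put $l_\pm=\langle y,n_\pm\rangle$ and $P_\pm=\langle\nabla H,n_\pm^\perp\rangle$. Then $l_\pm(x)>r$.

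At each point there is a vector $V$ with
$$dl_\pm(V)=1,\qquad|dP_\pm(V)|<2.$$
Indeed, if $D^2H(n_\pm^\perp,n_\pm^\perp)\ne0$, we can make $dP_\pm(V)=0$. Otherwise $V=n_\pm$ gives $dP_\pm(V)^2=-\det D^2H\le1$. A partition of unity gives a smooth field with the same two properties.

The integral curve of this field from $x$ stays in $l_\pm>r$, so it reaches $T$ within time $2\delta$. The variation of $P_\pm$ along it is at most $4\delta$.

The map $F=(P_+,P_-)$ has Jacobian at most $\sqrt\delta$ in absolute value, and $|d\nabla H|\le C\delta^{-1/2}|dF|$. By Lemma 13, $x$ is joined to $T$ by a path along which
$$\int|d\nabla H|\le C\delta^{-1/2}(\delta+\delta^{3/4})\le C\delta^{1/4}.$$
This path either reaches $Z$ or doubles $\delta$. Repeating the step and summing a geometric series proves the lemma. ∎

### 3.2 Extension of Lifts

For a closed elliptical region $E$, write $rE$ for its dilation about its center.

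**Lemma 9.** *For every $\Lambda$ there is $C$ with the following property. Let $E\subset\{|y|\le\Lambda\}$ be a closed elliptical region in a flat chart, and let $\gamma$ be a path of depth greater than $2C$ with $\nu(\gamma)\subset E$. Let $\gamma^*$ be the set of endpoints of paths of length at most $C$ that start on $\gamma$ and have Gauss image in $3E$.*

1. *If the ends of $\gamma$ have the same normal, they coincide.*
2. *If their normals lie in $rE$, where $0<r\le1$, the ends are joined by a path in $\gamma^*$ with Gauss image in $rE$.*
3. *If $\gamma$ is closed, every point about which $\nu\circ\gamma$ has nonzero winding number lies in $\nu(\gamma^*)$.*

*Proof.* Let $A$ be an affine map of the unit disc onto $E$. Replacing $H$ by $H\circ A/|\det A|$ preserves the determinant bound in (1). The length bound in (1) persists with a constant depending only on $\Lambda$. So we may take $E$ to be the unit disc.

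*Claim.* A simple polygonal arc $Z$ as in Lemma 8 cuts off a bounded region from the exterior of the circle. Every sufficiently deep lift of $Z$ extends to the closure of this region.

For $\rho\ge r$, consider the same assertion for all components of $Z\cap\{|y|>\rho\}$. It is vacuous for large $\rho$.

Suppose that it holds for all $\rho>\rho_0$. The function $|y|$ has finitely many local minima on $Z$. So the lift of a component at level $\rho_0$ extends to its region with the circular side removed. By Lemma 8, this extension takes values in a fixed compact subset of $S$. It therefore has bounded derivative and extends to the circular side. Thus the assertion holds at $\rho_0$.

For $\rho$ slightly below $\rho_0$, a component consists of two short tails and consecutive components $Z_1,\dots,Z_n$ at level $\rho_0$. Their regions $\Omega_i$ are pairwise disjoint, or nested, or meet at a common endpoint. If $Z_j\subset\Omega_i$, then the whole part of $Z$ between $Z_i$ and $Z_j$ lies in $\Omega_i$, because it cannot cross $Z_i$. By uniqueness the lifts agree on all overlaps. They extend to a neighborhood of $\bigcup\Omega_i$, and this neighborhood contains the new region when $\rho$ is near $\rho_0$. The claim follows by continuous induction.

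Next consider a simple closed polygon, lifted as a path from a base point. Apply the claim with a circle of small radius $r$ centered at the base point. The circular side lifts to an arc of length $O(r)$. Letting $r\to0$, we find that the lifted path is closed. By Lemma 8, the interior of the polygon lifts within bounded distance of it.

Finally, approximate $\nu\circ\gamma$ by a polygonal path and erase its simple loops in order. Each of them closes up in $S$, which gives part 1. A point of nonzero winding number is enclosed by one of these loops, which gives part 3. For part 2, take the loop-erased path and replace each excursion outside $rE$ by the circular side of its region. ∎

In a given gauge, the *chart at $\theta_0$* is
$$\big(\tan(\theta-\theta_0),\ u/\cos(\theta-\theta_0)\big),\qquad|\theta-\theta_0|<\pi/2.$$
It is an affine image of a flat chart, and its straight lines are the meridians and the sinusoids. A bounded set in it lies in a box and is bounded in the flat chart. So Lemma 9 applies in these charts, uniformly as $b\to0$.

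*Proof of Proposition 1.* Let $\gamma$ be a path in $Z$ whose ends satisfy $|\theta-\theta_0|\le\frac1{30}$. Put $\theta_1=\max_\gamma\theta-1$, and suppose that $\theta_1>\theta_0+\frac1{30}$.

After a small perturbation, $\gamma$ has finitely many excursions into $\theta>\theta_1$. Each lies in the chart at $\theta_1$, with its ends on the central meridian. Lemma 9(2), applied with a thin vertical ellipse, replaces each excursion by a path on which $|\theta-\theta_1|\le\frac14$.

After boundedly many such steps on the right and on the left, the path lies in $|\theta-\theta_0|\le\frac{31}{30}$ and in a bounded enlargement of $\gamma$. Parts 1 and 2 now follow from Lemma 9 in the chart at $\theta_0$.

If $\gamma$ is closed, apply Lemma 9(3) to the final loop and to the loop formed by each excursion and its replacement. This shows that every point of nonzero winding number for $\Phi\circ\gamma$ lies in the image of a bounded enlargement.

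For part 3, apply this to the loop formed by the two graphs and two narrow paths joining their ends. The resulting right inverse is continuous, because $\Phi$ is injective on a slightly larger enlargement. ∎

### 3.3 Limits of Enlargements

Consider a sequence of axes, uniformly bounded gauges, and path-connected sets $Z_k$ over a fixed box whose depths tend to infinity. Pass to a subsequence so that, for every large integer $n$, the closures of the images of $Z_k^n$ in the $(\theta,u)$-plane converge in the Hausdorff metric. The *limit set* $\Sigma$ is the closure of the union of these limits. It is connected.

**Lemma 10.** *Every compact subset of the interior of $\Sigma$ lifts into $Z_k^n$, for some $n$ and all large $k$. The set $\Sigma$ is the graph of a sinusoid, or the closed region on one side of such a graph, or a product $J\times\mathbb R$.*

*Proof.* Work in the chart at $\theta_0$, on the strip $|\theta-\theta_0|<\frac1{30}$. By Proposition 1, points approximating given points of $\Sigma$ in this strip can be joined within the chart.

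*Convexity.* Let $p,q\in\Sigma$, and suppose that a point $c$ between them has a neighborhood disjoint from $\Sigma$. Consider the two rays from $c$ perpendicular to $pq$. For each ray, choose a large disc that contains $p$ and $q$ in its interior and meets the ray only very near $c$. Lemma 9(2) joins the approximants of $p$ and $q$ over that disc. For large $k$ this path misses the ray. The two paths form a loop that winds around $c$, so Lemma 9(3) gives $c\in\Sigma$, a contradiction.

*Interior points.* Surround an interior point $c$ by a small triangle in $\Sigma$. Enclose each side in a disc that misses $c$, and join the approximants of the vertices over these discs. The resulting loop winds around a fixed neighborhood of $c$. Lemma 9(3), compactness and injectivity give the first assertion.

*There are no extreme points.* Suppose that $p$ is extreme, and take a small square $Q$ about $p$. There is a closed disc $O$, not containing $p$, whose interior contains $\Sigma\cap\partial Q$. Let $E\supset Q\cup O$ be a concentric disc. Choose $p_k$ in a fixed enlargement of $Z_k$, with image near $p$ and outside $O$. Let $\rho$ be the length distance from $p_k$ within the preimage of $3E$, and fix a large number $L$.

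For large $k$, the set $\{\rho\le L+1\}$ is embedded by $\Phi$ and its image is close to $\Sigma$. So the compact set $\Phi(\{\rho\le L\})\cap Q\setminus\operatorname{int}O$ misses $\partial Q$. Take a thin polygonal neighborhood of it. Outside $O$, the boundary of this neighborhood lifts into $\{L<\rho\le L+1\}$. It consists of loops and of arcs with ends on $\partial O$.

Close up the arcs over $O$ by Lemma 9(2). One of the resulting loops winds around $\Phi(p_k)$. By Lemma 9(3) and injectivity, $p_k$ is within a distance independent of $L$ of the set $\{\rho>L\}$. This is impossible for large $L$.

*Classification.* Let $J$ be the projection of $\Sigma$ to the $\theta$-axis. If $J$ is a point, then $\Sigma$ is a full meridian.

Otherwise, over the interior of $J$, the upper boundary of $\Sigma$ is locally concave in the charts. It is either identically $+\infty$ or, having no extreme points, a sinusoid. In the latter case $J=\mathbb R$, since an endpoint of $J$ would give an extreme point. The same reasoning applies to the lower boundary. Two sinusoids that are ordered on all of $\mathbb R$ coincide, and the result follows. ∎

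**Lemma 11.** *Suppose that the limit set of a sequence of points $y_k$, in the standard gauge, projects onto the whole $\theta$-axis. Then along a subsequence, $y_k$ has a ring in $y_k^n$ for some fixed $n$.*

*Proof.* There are paths $Z_k$ through $y_k$, in a fixed enlargement, whose range of $\theta$ contains $[-2,12]$. We may include a short vertical segment in each. Choose a sinusoid $s_k$ that minimizes $b_k=\max_{Z_k}|t-s_k|$. Then $b_k>0$, and the gauges $(s_k,b_k)$ are bounded.

Form the limit set of the $Z_k$ in these gauges. By minimality it is not the graph of a sinusoid. It meets each meridian over $[-2,12]$ at a point with $|u|\le1$. By Lemma 10, its interior contains $[-1,11]\times\{2\}$ or $[-1,11]\times\{-2\}$, and this segment lifts to the required ring. ∎

**Lemma 12.** *For every $\delta>0$, no spherical cap of radius $\delta$ has a lift of sufficiently large depth, uniformly over all such caps.*

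*Proof.* Suppose that there are lifted caps $K_k$ of radius $\delta<\pi/2$ and depth $D_k\to\infty$. Take $N$ at the center, so that the cap is $\{t\ge t_0\}$ together with the pole. Extend the lift to larger concentric caps for as long as it stays within distance $D_k/2$ of $K_k$.

For large $k$, this process cannot reach $t=-2$. If it did, the proof of Lemma 9 would extend the lift over a polygon around the opposite pole. We would obtain a lift of the whole sphere, whose image would be open and compact in $M$.

The process therefore stops at a cap $\{t\ge t_k\}$ with $t_k>-2$, whose boundary contains a point $y_k$ at distance $D_k/2$ from $K_k$. Normalize so that $\theta(y_k)=0$.

By injectivity, a point of $y_k^n$ with $t>t_0$ would lie over $K_k$, which is impossible for large $k$. By Lemma 10, the limit set of the $y_k$ thus projects onto the whole $\theta$-axis. Lemma 11 supplies a ring within a bounded distance $n$ of $y_k$.

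Proposition 1 lifts the region between this ring and a sufficiently high parallel of $K_k$. The lift is $2\pi$-periodic on that parallel, and hence everywhere, by uniqueness along meridians. The ring therefore projects to a closed curve that bounds an embedded disc in $M$ containing the center of $K_k$.

This curve lies in the ball of radius $n$ about $y_k$, and so the disc does too. This contradicts $D_k\to\infty$. ∎

*Proof of Theorem 3.* By Lemmas 10 and 12, every limit set in the standard gauge is a sinusoid or a meridian. We prove each part by considering a sequence of counterexamples.

For part 1, let the depths of $x_k$ tend to infinity. A limit set is never a point, so there are paths of bounded length from $x_k$ whose Gauss images reach distance $\frac1{10}$ from $\nu(x_k)$. Stop each path when this first happens, and choose $N$ orthogonal to the normals at its two ends. The new limit set contains $(0,0)$ and one of $(\pm\frac1{10},0)$, so it is $\{t=0\}$. Hence $(x_k,0)$ is $\eta$-adapted for large $k$.

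For part 2, let $Z_k$ have depth at least $k$ and contain a $1/k$-adapted point. The limit set of these points is $\{t=0\}$. The limit set of the $Z_k$ contains it, and so equals it. Thus $t\to0$ uniformly on every fixed enlargement of $Z_k$.

For part 3, let $y_k$ be $1/k$-adapted, with $-1\le\theta(y_k)\le11$ and with no ring in $y_k^k$. Their limit set is $\{t=0\}$, which contradicts Lemma 11. ∎

## A Appendix: Distance from Two One-Dimensional Bounds

The following lemma combines two paths, each controlling one coordinate, into a single path that controls both.

**Lemma 13.** *Let $\Omega$ be a closed Jordan domain with piecewise smooth boundary, and let $F=(P_1,P_2)$ be a $C^1$ local diffeomorphism near $\Omega$. Put $A=\int_\Omega|\det DF|$. Let $x\in\Omega$, and let $T\subset\Omega$ be compact and connected. Suppose that for $i=1,2$ there is a path in $\Omega$ from $x$ to $T$ along which $P_i$ has variation at most $v_i$. Then $x$ is joined to $T$ by a path in $\Omega$ with*
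$$\int|dF|\le v_1+v_2+4\sqrt A.$$

*Proof.* Measure lengths by $|dF|$, and let $\gamma$ be a shortest path from $x$ to $T$. For almost every $c$, the set $\{P_i=c\}$ consists of finitely many arcs that meet $\partial\Omega$ transversally at their ends. The map $F$ sends each arc onto a straight segment, so its subarcs are the unique shortest paths between their ends.

Hence, for almost every $c$, the path $\gamma$ meets each such arc at most once and changes sides when it does. An arc met by $\gamma$ therefore either meets $T$ or separates $x$ from $T$.

Remove the final part of $\gamma$ of length $\sqrt A$. We may assume that something remains. The variation of $P_i$ on the remainder is the integral over $c$ of the number of arcs that it meets.

The separating arcs contribute at most $v_i$, since the given path meets all of them. Each other arc has length at least $\sqrt A$, by the minimality of $\gamma$. By the coarea formula these arcs contribute at most $A/\sqrt A$. The total length of $\gamma$ is thus at most $v_1+v_2+3\sqrt A$. ∎
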